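\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\calclayout
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Four}{\mathrm F}
\newcommand{\pH}{{}^{\mathfrak p}H}
\newcommand{\ptau}{{}^{\mathfrak p}\tau}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Nori's connectivity theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Consider a family of complete intersections of large degree in a variety $X$ of characteristic $p$, whose base dominates a subvariety of bounded codimension in the space of equations and has equidimensional fibers over it. We show that the $\ell$-adic Gysin map of the total space is an isomorphism in twice the Lefschetz range. For $X$ smooth and projective, this is Nori's connectivity theorem in its full range. We deduce it from a bound on exceptional loci that doubles the range of a theorem of Raskin and Smith along Veronese varieties. Hodge theory is replaced by the Fourier transform and Deligne's theorems on the size and divisibility of Frobenius eigenvalues.
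\end{abstract}
\maketitle

\section{Introduction and statement of results}
Our goal is to prove the following theorem of Nori in positive characteristic. We state it with an affine space of equations.

\begin{theorem}[\cite{Nor93}, Theorem 4]\label{nori}
Let $X\subset\PP^N$ be a smooth complex projective variety of dimension $n+h$, and let $d_1,\dots,d_h$ be sufficiently large. For every smooth morphism $T\to\bigoplus_iH^0(X,\mathcal O(d_i))$, the corresponding family of complete intersections $Y_T\subset X\times T$ satisfies
\[
H^j(X\times T,Y_T;\QQ)=0\quad\text{for } j\le 2n.
\]
\end{theorem}

The Lefschetz hyperplane theorem gives only the range $j\le n$. Although Nori's statement is topological, its proof rests on mixed Hodge theory. It does not pass to characteristic $p$ by specialization, since $T$ need not be proper and may be wildly ramified over the space of equations. We will obtain the $\ell$-adic statement from a result on compactly supported cohomology that assumes neither smoothness nor properness.

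Let $k$ be an algebraically closed field of characteristic $p>0$, let $\ell\ne p$ be a prime, and take all cohomology with coefficients in $\Lambda=\overline\QQ_\ell$. Schemes are separated and of finite type. Fix $N,h\ge1$, and view
\[
E=\bigoplus_{i=1}^hH^0(\PP^N,\mathcal O(d_i))
\]
as an affine space. A \emph{family} is a nonempty scheme $T$ with a morphism $\pi:T\to E$, written $t\mapsto f_t$. Its \emph{excess} is the nonnegative integer
\[
\dim T\times_ET-2\dim T+\dim E.
\]
If $T$ is irreducible and the nonempty fibers of $\pi$ all have the same dimension, the excess is the codimension of $\overline{\pi(T)}$. Given $\phi:X\to\PP^N$, we write $Y_T\subset X\times T$ for the subscheme defined by $f_t(\phi(x))=0$.

\begin{theorem}\label{main}
For each $c\ge0$ there is an integer $d_0=d_0(p,N,c)$ with the following property. Suppose that $d_i\geq d_0$ for all $i$, that $T$ is a family of excess at most $c$, and that $\phi:X\to\PP^N$ has fibers of dimension at most $\delta$. Then the Gysin map
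\[
H^{q-2h}_c(Y_T)(-h)\to H^q_c(X\times T)
\]
is an isomorphism for $q>2(\dim T+h+\delta)$, and is surjective for $q=2(\dim T+h+\delta)$.
\end{theorem}

Suppose that $X\subset\PP^N$ is smooth of pure dimension $n+h$, that $T$ is smooth and connected, and that $Y_T$ is smooth of codimension $h$. The Gysin map is then dual to restriction in degree $j=2(n+h+\dim T)-q$, so Theorem \ref{main} says that
\begin{equation}\label{conn}
H^j(X\times T,Y_T)=0\quad\text{for }j\le2n.
\end{equation}
In the setting of Theorem \ref{nori}, take the $d_i$ so large that $E$ surjects onto $\bigoplus_iH^0(X,\mathcal O(d_i))$, and pull $T$ back to $E$. This multiplies $T$ by an affine space, and each connected component of the result has excess $0$. We obtain the following.

\begin{corollary}\label{norip}
Theorem \ref{nori} holds over $k$ for $\ell$-adic cohomology.
\end{corollary}

Behind Theorem \ref{main} is a bound on exceptional loci. For $x\in\PP^N$, let $T_x\subset T$ be the subscheme defined by $f_t(x)=0$.

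\begin{theorem}\label{loci}
Let the $d_i$ and $T$ be as in Theorem \ref{main}. For each $s\ge0$ there is a closed subset $Z_s\subset\PP^N$ of dimension less than $s$ such that, for $x\notin Z_s$, the Gysin map
\[
H^{q-2h}_c(T_x)(-h)\to H^q_c(T)
\]
is an isomorphism for $q>2(\dim T+h-s)$, and is surjective for $q=2(\dim T+h-s)$.
\end{theorem}

When $h=1$ and $0\notin\pi(T)$, the $T_x$ are the hyperplane sections of $T\to\PP(E)$ indexed by a Veronese variety. Theorem 1.2 of \cite{RS21} applies to all hyperplanes, and gives an exceptional locus of dimension less than $s$ at best for $q>2\dim T-(s-1)$. Along the Veronese variety, Theorem \ref{loci} replaces $s-1$ by $2(s-1)$.

Theorem \ref{main} has consequences for monodromy, algebraic cycles and point counts.

\begin{corollary}\label{apps}
Let the $d_i$ and $T$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Suppose that $T$ is smooth and connected, and parametrizes smooth complete intersections of dimension $n$ in $\PP^N$. Let $\mathbb V$ be the local system of their primitive cohomology. Then $H^i(T,\mathbb V)=0$ for $i<n$.
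\item Let $X\subset\PP^N$ be smooth and projective of dimension $n+h$, and let $Y$ be its complete intersection over a geometric generic point of $E$. If $\zeta\in CH^j(X)$ has nonzero $\ell$-adic class and $j<n$, then no nonzero multiple of $\zeta|_Y$ is algebraically equivalent to zero.
\item If $T$ and a subvariety $X\subset \PP^N$ are defined over a finite field, then over its finite extensions $\kappa$,
\[
\#Y_T(\kappa)=\frac{\#X(\kappa)\,\#T(\kappa)}{(\#\kappa)^h}+O\big((\#\kappa)^{\dim T}\big).
\]
\end{enumerate}
\end{corollary}

For instance, in (2) let $X$ be a quadric sixfold, $\zeta$ the difference of its two rulings, and $h=2$. Then $Y$ is a fourfold with $H^5(Y)=0$, and $\zeta|_Y$ is a homologically trivial $1$-cycle of infinite order in the Griffiths group. So Nori's examples exist in every characteristic.

\begin{remark}
The range in Theorem \ref{main} is optimal, as we check in Section 3. The bound $d_0$ is given explicitly in \eqref{constants} and does not depend on $X$, $\ell$ or $h$. It does depend on $p$, and it is much larger than the bounds known over $\mathbb C$. Our method therefore gives no new proof in characteristic zero. It also makes no claim about torsion coefficients.
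\end{remark}

The cone of the Gysin map is computed by restricting the Fourier transform of $\pi_!\Lambda$ to the functionals ``evaluate at a point''. Nori plays a bound on the Hodge filtration against the weight filtration. We play the divisibility of Frobenius eigenvalues against their absolute values. The divisibility supplied by Deligne's integrality theorem is too weak for this, and the work lies in improving it.

The improvement comes from the fact that evaluation commutes with $p$th powers. This places the evaluation functionals in a family of additive subgroups of large codimension, and restricting to an additive subgroup costs no divisibility. After restriction, the top perverse cohomology is supported on functionals that look like short sums of point masses with coefficients in $\FF_p$. Such sums can be separated by functions of very small degree over $\FF_p$, and this yields the missing divisibility. Section 2 carries out this argument, ending with Theorem \ref{core}. Section 3 derives the results above from it.

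\subsection{Past results}
Over $\mathbb C$, effective forms of Theorem \ref{nori} are due to Paranjape \cite{Par94}, Nagel \cite{Nag02} and Asakura--Saito \cite{AS06}. Voisin \cite{Voi03} and Otwinowska \cite{Otw04} treat families of positive codimension, the latter with asymptotically optimal bounds. All of these proofs use Hodge theory. We have not found a version of Theorem \ref{nori} in positive characteristic in the literature. There, the case $i=0$ of Corollary \ref{apps}(1) for dominant $T$ belongs to the monodromy theory of Lefschetz pencils \cite[XIX]{SGA7}, and Ji \cite{Ji21} has proved a Noether--Lefschetz theorem for class groups.

Raskin and Smith \cite{RS21} bound exceptional loci by bounding the support of the cone of the Gysin map. The use of perversity of the Fourier transform for such support estimates goes back to Katz--Laumon \cite{KL85}. Measuring degrees over the prime field to get divisibility of exponential sums is an idea of Moreno--Moreno \cite{MM95}. The deduction of Corollary \ref{apps}(2) from connectivity, and the example showing optimality, are Nori's.

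\section{The Fourier transform of a family}
\subsection{Notation and the basic setup}
Complexes are bounded and constructible, and functors are derived. We write $K\langle n\rangle=K(-n)[-2n]$, and $\pH^j$ and $\ptau$ for perverse cohomology and truncation. A \emph{constituent} of a perverse sheaf is a Jordan--H\"older factor. If $K$ lies in perverse degrees $\le j$, then its pullback along a morphism with fibers of dimension at most $\delta$ lies in perverse degrees $\le j+\delta$ \cite[4.2.4]{BBD}.

Fix a nontrivial character $\psi:\FF_p\to\Lambda^\times$, and let $\mathcal L(\varphi)$ be the Artin--Schreier sheaf of a function $\varphi$. We have $\mathcal L(\varphi^p)\cong\mathcal L(\varphi)$. For a vector space $V$ and a complex $K$ on $B\times V$, let
\[
\Four K=\pr_!\big(\pr^*K\otimes\mathcal L(\langle\ ,\ \rangle)\big)
\]
be the unshifted Fourier transform, a complex on $B\times V^\vee$. It commutes with base change in $B$, and $\Four\Lambda_V$ is the skyscraper $\Lambda_0\langle\dim V\rangle$. Moreover $\Four\Four K\cong[-1]^*K\langle\dim V\rangle$, and $\Four[\dim V]$ is a perverse $t$-exact equivalence \cite[1.2.2.1, 1.3.2.3]{Lau87}.

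Let $i:\mathcal Y\to\PP^N\times E$ be the universal complete intersection. It is smooth and connected of codimension $h$, so its cycle class is a map
\begin{equation}\label{gys}
i_*\Lambda\langle h\rangle\to\Lambda .
\end{equation}
The Gysin map of Theorem \ref{main} is obtained by pulling \eqref{gys} back to $X\times T$ and applying $R\Gamma_c$. The one in Theorem \ref{loci} is the case where $X$ is a point.

Let $\varpi:C\to\PP^N$ be the complement of the zero section in the total space of $\bigoplus_i\mathcal O(-d_i)$. There is an evaluation map $\ev:C\to E^\vee$. Over a standard chart $\A^N$, a point of $C$ is a pair $(x,y)$ with $y\in\A^h\setminus0$, and
\[
\ev(x,y)(f_1,\dots,f_h)=\sum_iy_if_i(x).
\]
Given a family $T$, we set
\[
D=\dim T,\qquad m=\dim E,\qquad P=\Four(\pi_!\Lambda),\qquad Q=\varpi_!\,\ev^*P .
\]

\begin{lemma}\label{cone}
For every $\phi:X\to\PP^N$ there is an exact triangle
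\[
R\Gamma_c(X,\phi^*Q)\to R\Gamma_c(Y_T)\langle h\rangle\to R\Gamma_c(X\times T)\xrightarrow{+1}
\]
whose second arrow is a nonzero multiple of the Gysin map.
\end{lemma}
\begin{proof}
Let $\overline C$ be $C$ together with the zero section. The $!$-pushforward of $\mathcal L(\sum y_if_i(x))$ from $\overline C\times E$ to $\PP^N\times E$ is $i_*\Lambda\langle h\rangle$. Restriction to the zero section maps it to $\Lambda$. By purity, the maps $i_*\Lambda\langle h\rangle\to\Lambda$ form a line spanned by \eqref{gys}. Our map is nonzero: locally on $\PP^N$, it is the pullback along the smooth surjection $(x,f)\mapsto f(x)\in\A^h$ of the Fourier transform of $\Lambda_{\A^h}\to\Lambda_0$. Its fiber is the $!$-pushforward of the same sheaf from $C\times E$. Now pull back to $X\times T$ and apply $R\Gamma_c$ and base change.
\end{proof}

\subsection{Divisibility of Frobenius eigenvalues}
In this subsection, schemes are defined over a finite field of characteristic $p$. Let $b\in\QQ$. We call a complex \emph{$b$-integral} if, at each closed point with residue field $\FF_{p^\nu}$, every eigenvalue of geometric Frobenius on its stalk is $p^{\nu b}$ times an algebraic integer. A constant twist reduces the following theorem to its usual form, where $b=0$.

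\begin{theorem}[Deligne; \cite{SGA7}, XXI, \S5]\label{deligne}
Let $u:B\to B'$ have fibers of dimension at most $\delta$, and let $\mathcal F$ be a $b$-integral sheaf on $B$. Then $R^ju_!\mathcal F$ is $(b+\max(0,j-\delta))$-integral.
\end{theorem}

In particular, $u_!$ and $\Four$ preserve $b$-integrality. The next lemma also follows from the stability of integrality under $*$-pushforward (see \cite{Zhe08}), but a direct proof is short.

\begin{lemma}\label{constituents}
Let $B$ be affine. A simple perverse sheaf on $B$ that is $b$-integral on a dense open subset of its support is $b$-integral. Every constituent of a $b$-integral perverse sheaf on $B$ is $b$-integral.
\end{lemma}
\begin{proof}
Let $R$ be a constituent of a $b$-integral perverse sheaf $K$, with support $W$. We first show that $R$ is $b$-integral on a dense open subset of $W$. By Noether normalization, we can embed $B$ as a closed subscheme of some $\A^s\times V$ so that $W\to\A^s$ is finite and surjective. Up to shift, $\Four R$ is a constituent of $\Four K$. On a dense open subset $U\subset\A^s\times V^\vee$, it is therefore a lisse subquotient of $\Four K$, and so is $b$-integral. Its stalk at $(y,f)$ is the sum over the points $(y,v)\in W$ of $R_{(y,v)}\otimes\mathcal L(\langle v,f\rangle)$. Hence $R$ is $b$-integral over the image of $U$ in $\A^s$.

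It remains to prove the first assertion, which we do by induction on the dimension of the support $W$ of the simple sheaf $R$. Choose a dense affine open $u:U\to W$ on which $R$ is $b$-integral. Then $u_!u^*R$ is perverse and $b$-integral, and it surjects onto $R$. The constituents of the kernel have smaller support, and they are generically $b$-integral by the previous paragraph. By induction the kernel is $b$-integral, and so $R$ is too.
\end{proof}

We say that a complex $K$ on $B$ has \emph{size} $\le a$ if, for every $i$, every integral closed subscheme $W\subset B$ has a dense open subset on which $\mathcal H^iK$ is $(i+\dim W-a)$-integral. For example, $\Lambda_B$ has size $\le\dim B$. The condition is stable under extensions and under tensoring with $\mathcal L(\varphi)$. Also, $K$ has size $\le a$ if and only if $K\langle n\rangle$ has size $\le a+n$.

\begin{lemma}\label{size}
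Let $K$ be a complex on $B$.
\begin{enumerate}
\item If $K$ has size $\le a$, then so does $u_!K$ for any $u:B\to B'$.
\item If $K$ has size $\le a$, and $u:B'\to B$ has fibers of dimension at most $\delta$, then $u^*K$ has size $\le a+\delta$.
\item If $B$ is affine, then $K$ has size $\le a$ if and only if, for all $j$, every constituent of $\pH^jK$ is $(j-a)$-integral.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) follows from the definition. By noetherian induction, a complex of size $\le a$ is an iterated extension of complexes $w_!\mathcal F[-i]$. Here $w:W\to B$ is the immersion of a smooth connected affine scheme, and $\mathcal F$ is lisse and $(i+\dim W-a)$-integral.

For (1), let $W'\subset B'$ be integral and closed. Over a dense open subset of $W'$, the fibers of $uw$ are empty or have dimension at most $\dim W-\dim W'$. By Theorem \ref{deligne}, $R^j(uw)_!\mathcal F$ is $(i+j+\dim W'-a)$-integral there.

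For (3), the complex $w_!\mathcal F[-i]$ lies in the single perverse degree $j=i+\dim W$ and is $(j-a)$-integral. Lemma \ref{constituents} gives the forward implication. Conversely, let $R$ be perverse and $(j-a)$-integral. If $\mathcal H^i(R[-j])$ is nonzero at the generic point of $W$, then $i+\dim W\le j$. So $R[-j]$ has size $\le a$.
\end{proof}

A complex $K$ on $B\times V$ has \emph{Fourier size} $\le a$ if $\Four K$ has size $\le a+\dim V$. When $B$ is affine, Lemma \ref{size}(3) and $t$-exactness show that this is equivalent to:
\begin{equation}\label{fsize}
\Four R\text{ is $(j-a)$-integral for all $j$ and all constituents $R$ of }\pH^jK.
\end{equation}
In that case a bound on Fourier size is inherited by perverse truncations.

\begin{lemma}\label{restrict}
Let $K$ be a complex on $B\times V$ of Fourier size $\le a$.
\begin{enumerate}
\item Let $(u,\sigma):B'\to B\times V$ be a morphism such that $u$ has fibers of dimension at most $\delta$. Then $(u,\sigma)^*K$ has size $\le a+\delta$.
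\item Let $\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n:B\to V^\vee$ be morphisms, and let $H\subset B\times V$ be defined by the equations $\langle v,\alpha_i\rangle=\langle v,\beta_i\rangle^p$. Then $K\otimes\Lambda_H$ has Fourier size $\le a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Fourier inversion, $(u,\sigma)^*K\langle\dim V\rangle$ is the $!$-pushforward to $B'$ of $(u\times1)^*\Four K\otimes\mathcal L(-\langle\sigma,\cdot\,\rangle)$. By Lemma \ref{size}, this has size $\le a+\dim V+\delta$.

(2) Let $\gamma_1,\dots,\gamma_n$ be coordinates on $\A^n$. Since $\gamma\mapsto\gamma^p$ is a universal homeomorphism, $\Lambda_H\langle n\rangle$ is the $!$-pushforward along $\A^n$ of
\[
\mathcal L\Big(\sum_i\gamma_i^p\big(\langle v,\alpha_i\rangle-\langle v,\beta_i\rangle^p\big)\Big)\cong\mathcal L\Big(\Big\langle v,\sum_i(\gamma_i^p\alpha_i-\gamma_i\beta_i)\Big\rangle\Big).
\]
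The right side is linear in $v$. Therefore $\Four(K\otimes\Lambda_H)\langle n\rangle\cong\pr_!\theta^*\Four K$, where $\theta:B\times V^\vee\times\A^n\to B\times V^\vee$ translates the second coordinate by $\sum_i(\gamma_i^p\alpha_i-\gamma_i\beta_i)$. The fibers of $\theta$ have dimension $n$, so this complex has size $\le a+\dim V+n$.
\end{proof}

\subsection{Sums of point masses}
Fix positive integers $r$ and $\mu$, and put
\[
e=p^\mu+pr,\qquad\epsilon=\frac{Nr^2}{\mu(p-1)}.
\]
Let $\Omega$ be the set of sequences $w=(w_0,\dots,w_e)$ in $\overline\FF_p$ of the form
\begin{equation}\label{mass}
w_a=\sum_{i=1}^\rho\omega_iu_i^a,\qquad0\le\rho\le r,\quad\omega_i\in\FF_p,\quad u_i\in\overline\FF_p .
\end{equation}
The \emph{rank} of $w$ is the least possible $\rho$. In an expression of minimal length, the $u_i$ are distinct and the $\omega_i$ are nonzero.

Let $\kappa=\FF_{p^\nu}$, where $\mu$ divides $\nu$. An $\overline\FF_p$-valued function on a $\kappa$-vector space has \emph{$\FF_p$-degree} $\le\Delta$ if it is a polynomial of degree at most $\Delta$ in $\FF_p$-valued additive functions. A polynomial has $\FF_p$-degree at most its degree, and raising a function to the $p$th power does not increase its $\FF_p$-degree.

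\begin{lemma}\label{separate}
For each nonempty $\Sigma\subset\Omega\cap\kappa^{e+1}$, there is a function on $\kappa^{e+1}$ of $\FF_p$-degree $\le r^2\nu/\mu+p^r$ that is nonzero at exactly one point of $\Sigma$.
\end{lemma}
\begin{proof}
Choose $w^0\in\Sigma$ of maximal rank $\rho$. If $\rho=0$, take the constant function $1$. Otherwise, let $\theta\in\kappa[U_1,\dots,U_\rho]$ be symmetric, of degree less than $p^\mu$ in each variable. Expand
\[
\theta\cdot\prod_{i<j}(U_j-U_i)\cdot\prod_iU_i^{i-1}
\]
into monomials, and replace each $U_1^{a_1}\cdots U_\rho^{a_\rho}$ by $w_{a_1}\cdots w_{a_\rho}$. All exponents are at most $e$, so this defines a form $J_\theta(w)$ of degree $\rho$. When we substitute \eqref{mass}, the terms that repeat a point $u_i$ vanish. So $J_\theta(w)=0$ if $w$ has rank less than $\rho$, while in rank $\rho$,
\[
J_\theta(w)=\theta(u)\prod_i\omega_i\prod_{i<j}(u_j-u_i)^2=\theta(u)J_1(w),\qquad J_1(w)\neq0.
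\]
In particular, for $w\in\Sigma$ of rank $\rho$, the elementary symmetric functions $\sigma_j(u)=J_{\sigma_j}(w)/J_1(w)$ lie in $\kappa$.

Let $u^0$ be the tuple attached to $w^0$, and set
\[
\theta_j=(\sigma_j-\sigma_j(u^0))^{p^\mu-1},\qquad\gamma=\frac{p^\nu-1}{p^\mu-1},\qquad J=\prod_{j=1}^\rho\big(J_1^\gamma-J_{\theta_j}^\gamma\big).
\]
Since $\gamma$ is a sum of $\nu/\mu$ powers of $p$, the function $J$ has $\FF_p$-degree $\le\rho^2\nu/\mu$. It vanishes at points of rank less than $\rho$. At a point of $\Sigma$ of rank $\rho$, its $j$th factor is
\[
J_1^\gamma\cdot\big(1-(\sigma_j(u)-\sigma_j(u^0))^{p^\nu-1}\big).
\]
So $J$ is nonzero exactly when $u$ is a permutation of $u^0$. As the $\omega_i$ lie in $\FF_p$, there are at most $p^r$ such points. For each one other than $w^0$, multiply $J$ by an affine linear function that vanishes there and not at $w^0$.
\end{proof}

Let $A=(\A^{e+1})^N$, and let $v$ be a valuation on $\overline\QQ\subset\Lambda$ with $v(p)=1$.

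\begin{lemma}\label{uncertainty}
Let $\Phi:A(\kappa)\to\overline\QQ$ be supported on $\Omega^N$. Suppose that
\[
v\Big(\sum_w\Phi(w)\psi(\chi(w))\Big)\ge\nu b
\]
for every additive $\chi:A(\kappa)\to\FF_p$. Then $v(\Phi(w))\ge\nu(b-\epsilon)-Np^r$ for all $w$.
\end{lemma}
\begin{proof}
We may assume $\Phi\ne0$. Let $\Sigma$ be the set on which $v(\Phi)$ is minimal, and let $w^1\in\Sigma$. The reduction $\overline\Phi$ of $\Phi/\Phi(w^1)$ is an $\overline\FF_p$-valued function with support $\Sigma$. Apply Lemma \ref{separate} to the $N$ coordinates in turn, each time keeping only the points of $\Sigma$ not yet killed. The product is a function of $\FF_p$-degree $\le\Delta=N(r^2\nu/\mu+p^r)$ that is nonzero at exactly one point of $\Sigma$. Hence there are additive functions $\chi_1,\dots,\chi_n:A(\kappa)\to\FF_p$, with $n\le\Delta$, such that
\[
\sum_w\overline\Phi(w)\chi_1(w)\cdots\chi_n(w)\ne0.
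\]
For $a\in\FF_p$, the number $(\psi(a)-1)/(\psi(1)-1)$ reduces to $a$, and $v(\psi(1)-1)=1/(p-1)$. It follows that
\[
v\Big(\sum_w\Phi(w)\prod_{i=1}^n\big(\psi(\chi_i(w))-1\big)\Big)=v(\Phi(w^1))+\frac n{p-1}.
\]
The sum on the left is an integer combination of the sums in the hypothesis. So $v(\Phi(w^1))\ge\nu b-\Delta/(p-1)$, as required.
\end{proof}

\subsection{The support of the Fourier transform}
Given $c$, let $r=N+c$, and let $\mu$ be the least integer with $\mu(p-1)>2Nr^2$. Thus $\epsilon<1/2$. With $e=p^\mu+pr$ as above, put
\begin{equation}\label{constants}
L=e+2r,\qquad d_0=pL+Np(r+1).
\end{equation}
We assume from now on that $d_i\ge d_0$ for all $i$. The following theorem is the heart of the paper.

\begin{theorem}\label{core}
Let $T$ be a family over $k$ of excess at most $c$. Whenever $\mathcal H^q(\ev^*P)\ne0$,
\[
q+2\dim\supp\mathcal H^q(\ev^*P)\le2D+2h.
\]
\end{theorem}

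Section 3 will use it in the following form.

\begin{corollary}\label{corecor}
Whenever $\mathcal H^qQ\ne0$, we have $q+2\dim\supp\mathcal H^qQ\le2D+2h$.
\end{corollary}
\begin{proof}
Any $!$-pushforward $u_!$ preserves an upper bound on $q+2\dim\supp\mathcal H^q$. Indeed, let $\mathcal F$ be a sheaf whose support has dimension $s$. Then $R^ju_!\mathcal F$ is supported where this support has fibers of dimension at least $j/2$, and that locus has dimension at most $s-j/2$.
\end{proof}

We prepare for the proof of Theorem \ref{core} by constructing the additive subgroups. All of the following objects are defined over $\FF_p$. Identify the first summand of $E$ with the polynomials of degree at most $d_1$ in $x_1,\dots,x_N$, so that any $\xi\in E^\vee$ can be evaluated on these. Let $G$ be the space of polynomials of degree less than $p(r+1)$ in each variable. By \eqref{constants}, $gx_j^a\in E$ for $g\in G$ and $a\le pL$. Define $H\subset G\times E^\vee$ by the equations
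\begin{equation}\label{additive}
\xi(gx_j^{pa})=\xi(gx_j^a)^p,\qquad1\le j\le N,\quad0\le a\le L.
\end{equation}
Let $\rk_j(\xi)$ be the dimension of the span of the functionals $g\mapsto\xi(gx_j^{pa})$ on $G$, for $0\le a\le L$. Let $H_r\subset H$ be the closed subset where $\rk_j(\xi)\le r$ for all $j$. Finally, define linear maps
\[
\lambda_g:E^\vee\to A,\qquad\lambda_g(\xi)=\big(\xi(gx_j^a)\big)_{1\le j\le N,\ 0\le a\le e}.
\]

\begin{lemma}\label{lowrank}
The fibers of $H\setminus H_r\to E^\vee$ have dimension at most $\dim G-r-1$. If $(g,\xi)\in H_r(\overline\FF_p)$, then $\lambda_g(\xi)\in\Omega^N$.
\end{lemma}
\begin{proof}
Fix $\xi$, and view \eqref{additive} as equations in $g$. The right sides have differential zero. So every tangent space of the fiber has dimension at most $\dim G-\rk_j(\xi)$, which proves the first claim.

For the second, fix $j$ and write $x=x_j$. We have $G=\bigoplus_{b=0}^rx^{pb}G'$, where $G'\subset G$ consists of the elements of degree less than $p$ in $x$. For $0\le a\le L+r$, let $\xi_a$ be the functional $g'\mapsto\xi(g'x^{pa})$ on $G'$. By hypothesis, the vectors
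\[
\Xi_a=(\xi_a,\dots,\xi_{a+r}),\qquad0\le a\le L,
\]
span a space of dimension at most $r$. So there is a relation $\sum_{i=0}^\rho t_i\Xi_i=0$ with $\rho\le r$ and $t_\rho=1$. Put $\eta_a=\sum_it_i\xi_{a+i}$, so that $\eta_0=\dots=\eta_r=0$.

We claim that $\eta_a=0$ for all $a\le L-r$. If not, let $a_0$ be the first index with $\eta_{a_0}\ne0$. The $r+1$ vectors
\[
(\eta_a,\dots,\eta_{a+r})=\sum_it_i\Xi_{a+i},\qquad a_0-r\le a\le a_0,
\]
have their first nonzero entries in distinct positions. They are therefore independent, a contradiction.

Writing $g=\sum_bx^{pb}g'_b$, we deduce that for $0\le a\le L-2r=e$,
\[
\sum_it_i\,\xi(gx^{p(a+i)})=\sum_b\eta_{a+b}(g'_b)=0.
\]
Let $w_a=\xi(gx^a)$. By \eqref{additive}, this says that $\sum_it_i^{1/p}w_{a+i}=0$. Hence there is a linear functional $w$ on
\[
S=\overline\FF_p[U]\Big/\Big(\sum_it_i^{1/p}U^i\Big)
\]
with $w(U^a)=w_a$ for $a\le e$. Since $pr\le e$, the equations \eqref{additive} give $w(y^p)=w(y)^p$ for $y=1,U,\dots,U^{\rho-1}$, and so for all $y\in S$. Thus $w$ kills nilpotents and takes values in $\FF_p$ on idempotents. It is therefore an $\FF_p$-linear combination of at most $r$ evaluations, which is \eqref{mass}.
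\end{proof}

Let $\Gamma:G\times E^\vee\to(G\times A)\times E^\vee$ be the closed immersion $(g,\xi)\mapsto(g,\lambda_g(\xi),\xi)$. The next lemma says that, on $H_r$, the value of $\lambda$ can be turned into a parameter at almost no cost.

\begin{lemma}\label{isolate}
Over a finite field, let $K$ be a complex on $G\times E^\vee$ of Fourier size $\le a$ that is supported on $H_r$. Then $\Gamma_*K$ has Fourier size $\le a+\epsilon$ over the base $G\times A$.
\end{lemma}
\begin{proof}
By \eqref{fsize}, it suffices to show the following: if $R$ is a simple perverse sheaf supported on $H_r$ and $\Four R$ is $b$-integral, then $R'=\Four\Gamma_*R$ is $(b-\epsilon)$-integral. By Fourier inversion, $R$ is $(b-m)$-integral, and hence so is $R'$. So the eigenvalues of $R'$ are algebraic and integral away from $p$, and we need only consider valuations $v$ above $p$.

Let $\kappa=\FF_{p^\nu}$ contain the ground field, with $\mu\mid\nu$, and fix $(g,f)\in(G\times E)(\kappa)$. Let $\Phi(w)$ be the trace of Frobenius on $R'$ at $(g,w,f)$. Writing $t_R$ for the trace function of $R$, we have
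\[
\Phi(w)=\sum_{\xi\in E^\vee(\kappa),\ \lambda_g(\xi)=w}t_R(g,\xi)\,\psi\big(\operatorname{Tr}_{\kappa/\FF_p}\xi(f)\big).
\]
By Lemma \ref{lowrank}, $\Phi$ is supported on $\Omega^N$. Every additive $\chi:A(\kappa)\to\FF_p$ is the trace of some $y\in A^\vee(\kappa)$. The sum $\sum_w\Phi(w)\psi(\chi(w))$ is then the trace of Frobenius on $\Four R$ at $(g,f+\lambda_g^\vee y)$, so it has valuation at least $\nu b$. Lemma \ref{uncertainty} gives
\begin{equation}\label{tracebound}
v(\Phi(w))\ge\nu(b-\epsilon)-Np^r.
\end{equation}

The complex $R'$ is a shift of a simple perverse sheaf. On a dense open subset of its support, it is a lisse sheaf in a single degree. Let $\alpha_i$ be its eigenvalues at a closed point of this subset with residue field $\FF_{p^{\nu_0}}$, and let $\beta_i=(\alpha_ip^{-\nu_0(b-\epsilon)})^\mu$. By \eqref{tracebound}, the power sums $\sum_i\beta_i^n$ are $v$-adically bounded as $n$ varies. The series $\sum_n(\sum_i\beta_i^n)z^n$ therefore converges on the open unit disc. It is a rational function with a pole at each $\beta_i^{-1}$, so $v(\beta_i)\ge0$. Thus $R'$ is generically $(b-\epsilon)$-integral, and Lemma \ref{constituents} finishes the proof.
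\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Spread the family out over an integral $\FF_p$-scheme of finite type. The formation of $\ev^*P$ commutes with base change. The dimensions of $T$, of $T\times_ET$ and of the supports in question are constant over a dense open subset of the base. So we may assume that $T$ is defined over a finite field. The open sets on which one homogeneous coordinate and one $y_i$ are nonzero cover $C$. By symmetry, it suffices to work on
\[
C^\circ=\{(x,y)\in\A^N\times\A^h: y_1\ne0\}.
\]

\emph{Step 1: two bounds on $P$.} The complex $\pi_!\Lambda$ has size $\le D$ by Lemma \ref{size}(1). By Fourier inversion, $P$ has Fourier size $\le D$.

Next, $R^i\pi_!\Lambda$ is supported where the fibers of $\pi$ have dimension at least $i/2$. This locus has dimension at most $\dim T\times_ET-i$. As in \cite{RS21}, it follows that $\pi_!\Lambda$ lies in perverse degrees $\le\dim T\times_ET\le 2D-m+c$. Hence $P$ lies in perverse degrees $\le2D+c$.

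\emph{Step 2: restriction to $H$.} Let $P_H=\pr^*P\otimes\Lambda_H$, a complex on $G\times E^\vee$. By Lemmas \ref{size}(2) and \ref{restrict}(2), it has Fourier size $\le D+\dim G$. Set
\[
j_0=2D+\dim G-N,\qquad K=\ptau_{\ge j_0}P_H.
\]
By Step 1 and Lemma \ref{lowrank}, away from $H_r$ the complex $P_H$ lies in perverse degrees $\le2D+c+\dim G-r-1=j_0-1$. So $K$ is supported on $H_r$. By \eqref{fsize}, it still has Fourier size $\le D+\dim G$. Lemma \ref{isolate} shows that $\Gamma_*K$ has Fourier size $\le D+\dim G+\epsilon$.

\emph{Step 3: restriction to evaluation functionals.} Let
\[
B=\{(g,x,y')\in G\times\A^N\times\A^{h-1}:g(x)\ne0\},
\]
and define $\beta:B\to C^\circ$ by $\beta(g,x,y')=(x,(g(x)^{-1},y'))$. This is a trivial bundle with fiber $\A^{\dim G-1}$. Define $\iota:B\to G\times E^\vee$ by $\iota=(g,\ev\circ\beta)$. It is injective on geometric points. The functional $\xi=\ev(\beta(g,x,y'))$ takes the polynomial $gx_j^a$ to the $a$th power of the $j$th coordinate of $x$. This has two consequences. First, $\iota$ factors through $H$, so
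\[
\iota^*P_H=\beta^*\ev^*P.
\]
Second, $\lambda_g(\xi)$ determines $x$, so the composite of $\Gamma\iota$ with the projection to $G\times A$ has fibers of dimension at most $h-1$. By Lemma \ref{restrict}(1),
\begin{equation}\label{final}
\iota^*K=(\Gamma\iota)^*\Gamma_*K\quad\text{has size}\quad\le D+\dim G+h-1+\epsilon.
\end{equation}

\emph{Step 4: comparison with weights.} Suppose that $\mathcal H^q(\ev^*P)$ is nonzero at the generic point of an integral closed subscheme $W\subset C^\circ$ of dimension $s$, and that
\[
q+2s\ge2D+2h+1.
\]
Let $W'=\beta^{-1}(W)$, which is integral of dimension $s+\dim G-1$. Since $s\le N+h$,
\[
q+\dim W'\ge2D+2h-s+\dim G>j_0.
\]
The complex $\iota^*\,\ptau_{<j_0}P_H$ lies in perverse degrees $<j_0$, because $\iota$ is quasi-finite. So its cohomology sheaves in degrees $\ge q$ vanish at the generic point of $W'$. On a dense open subset of $W'$, we therefore have $\mathcal H^q(\beta^*\ev^*P)\cong\mathcal H^q(\iota^*K)$. By \eqref{final}, after shrinking this subset, the sheaf is nonzero at every point and $b$-integral for
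\[
b=q+s-D-h-\epsilon\ \ge\ \frac q2+\frac12-\epsilon\ >\ \frac q2.
\]
Let $\alpha$ be one of its eigenvalues at a closed point with residue field $\FF_{p^\nu}$. The stalk there has the form $H^q_c(T,\mathcal L(\varphi))$. By \cite[3.3.4]{Del80}, every complex conjugate of $\alpha$ has absolute value at most $p^{\nu q/2}$. Then $\alpha p^{-\nu b}$ is a nonzero algebraic integer all of whose conjugates have absolute value less than $1$. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{main} and its consequences}
We keep the notation of Section 2, with $d_0$ given by \eqref{constants}.

Let $\phi:X\to\PP^N$ have fibers of dimension at most $\delta$. By Corollary \ref{corecor}, the support of $\mathcal H^i(\phi^*Q)$ is empty or has dimension at most $D+h+\delta-i/2$. Hence $H^j_c(X,\mathcal H^i(\phi^*Q))=0$ when $i+j>2(D+h+\delta)$, and so
\[
H^q_c(X,\phi^*Q)=0\quad\text{for }q>2(D+h+\delta).
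\]
By Lemma \ref{cone}, the Gysin map in degree $q$ is injective if $H^q_c(X,\phi^*Q)=0$, and surjective if $H^{q+1}_c(X,\phi^*Q)=0$. This proves Theorem \ref{main}, and with it \eqref{conn} and Corollary \ref{norip}.

For Theorem \ref{loci}, let $Z_s$ be the closure of the union of the supports of the $\mathcal H^qQ$ with $q>2(D+h-s)$. It has dimension less than $s$ by Corollary \ref{corecor}. Now apply Lemma \ref{cone} to a point $x\notin Z_s$.

\begin{proof}[Proof of Corollary \ref{apps}]
(1) Take $X=\PP^N$, and let $u:Y_T\to T$ be the projection. The powers of the hyperplane class give a map $\bigoplus_{j=0}^n\Lambda\langle j\rangle\to u_*\Lambda$. It is split by the Poincar\'e pairing with the same powers, and the complement is $\mathbb V[-n]$. For $i<n$, the image of $H^{n+i}(\PP^N\times T)$ in $H^{n+i}(Y_T)$ lies in the first summand. By \eqref{conn} this image is everything, so $H^i(T,\mathbb V)=0$.

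(2) Suppose that $a\zeta|_Y$ is algebraically trivial, with $a\ne0$. Spreading out, we obtain the following data:
\begin{itemize}
\item a smooth connected $T'$, quasi-finite and dominant over $E$, such that $Y_{T'}\to T'$ is smooth of relative dimension $n$;
\item a smooth family of connected projective curves $T''\to T'$ with sections $s_0$ and $s_1$;
\item a class $\theta\in CH^j(Y_{T''})$ with $s_1^*\theta-s_0^*\theta=a\zeta|_{Y_{T'}}$.
\end{itemize}
Both $T'$ and $T''$ have excess $0$, even if $T'\to E$ is inseparable. Since $2j<2n$, \eqref{conn} shows that the class of $\theta$ extends to some $\gamma\in H^{2j}(X\times T'')(j)$. The class $s_1^*\gamma-s_0^*\gamma-a[\zeta]$ on $X\times T'$ vanishes on $Y_{T'}$, so it is zero by \eqref{conn}. On a fiber $X\times\{t\}$ we have $s_1^*\gamma=s_0^*\gamma$, because the curve over $t$ is connected. Thus $[\zeta]=0$, a contradiction.

(3) The Gysin map commutes with Frobenius. In the trace formula for $(\#\kappa)^h\#Y_T(\kappa)-\#(X\times T)(\kappa)$, the terms of degree $q>2(D+h)$ therefore cancel. The remaining terms are $O((\#\kappa)^{D+h})$ by \cite[3.3.4]{Del80}.
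\end{proof}

To see that the range in Theorem \ref{main} is optimal, take $X=\PP^N$ with $h\le N$, and let $T=\mathcal Y$. This family has excess $0$ and dimension $D=N+m-h$. Counting the $f$ that vanish at a given pair of points shows that the error term in Corollary \ref{apps}(3) equals
\[
\#\PP^N(\kappa)\big((\#\kappa)^{m-h}-(\#\kappa)^{m-2h}\big)\sim(\#\kappa)^D.
\]
If the threshold in Theorem \ref{main} could be lowered by one, the error would be $O((\#\kappa)^{D-1/2})$.

\begin{remark}
The proof of Theorem \ref{core} uses only three properties of $\pi_!\Lambda$: its size, its perverse amplitude and its weights. Suppose that $T$ is defined over a finite field, and that $\mathcal F$ is a $0$-integral sheaf on $T$, mixed of weights $\le w$ for an integer $w\geq0$. Then $\pi_!\mathcal F$ satisfies the first two bounds unchanged. So Theorems \ref{main} and \ref{loci} hold with coefficients in $\mathcal F$ and the same $d_0$, provided the thresholds for $q$ are raised by $w$.
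\end{remark}

\begin{thebibliography}{SGA7}

\bibitem[AS06]{AS06}
M.~Asakura and S.~Saito.
\newblock Generalized Jacobian rings for open complete intersections.
\newblock {\em Math. Nachr.}, 279:5--37, 2006.

\bibitem[BBD]{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne.
\newblock Faisceaux pervers.
\newblock {\em Ast\'erisque}, 100, 1982.

\bibitem[Del80]{Del80}
P.~Deligne.
\newblock La conjecture de Weil. II.
\newblock {\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[Ji21]{Ji21}
L.~Ji.
\newblock The Noether--Lefschetz theorem in arbitrary characteristic.
\newblock arXiv:2107.12962, 2021.

\bibitem[KL85]{KL85}
N.~M. Katz and G.~Laumon.
\newblock Transformation de Fourier et majoration de sommes exponentielles.
\newblock {\em Publ. Math. IH\'ES}, 62, 1985.

\bibitem[Lau87]{Lau87}
G.~Laumon.
\newblock Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil.
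\newblock {\em Publ. Math. IH\'ES}, 65:131--210, 1987.

\bibitem[MM95]{MM95}
O.~Moreno and C.~J. Moreno.
\newblock Improvements of the Chevalley--Warning and the Ax--Katz theorems.
\newblock {\em Amer. J. Math.}, 117:241--244, 1995.

\bibitem[Nag02]{Nag02}
J.~Nagel.
\newblock Effective bounds for Hodge-theoretic connectivity.
\newblock {\em J. Algebraic Geom.}, 11:1--32, 2002.

\bibitem[Nor93]{Nor93}
M.~V. Nori.
\newblock Algebraic cycles and Hodge theoretic connectivity.
\newblock {\em Invent. Math.}, 111:349--373, 1993.

\bibitem[Otw04]{Otw04}
A.~Otwinowska.
\newblock Asymptotic bounds for Nori's connectivity theorem.
\newblock arXiv:math/0403150, 2004.

\bibitem[Par94]{Par94}
K.~H. Paranjape.
\newblock Cohomological and cycle-theoretic connectivity.
\newblock {\em Ann. of Math.}, 139:641--660, 1994.

\bibitem[RS21]{RS21}
S.~Raskin and G.~Smith.
\newblock Exceptional loci in Lefschetz theory.
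\newblock arXiv preprint, 2021.

\bibitem[SGA7]{SGA7}
P.~Deligne and N.~M. Katz.
\newblock {\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}.
\newblock Lecture Notes in Math. 340. Springer, 1973.

\bibitem[Voi03]{Voi03}
C.~Voisin.
\newblock A geometric application of Nori's connectivity theorem.
\newblock arXiv:math/0306400, 2003.

\bibitem[Zhe08]{Zhe08}
W.~Zheng.
\newblock Sur la cohomologie des faisceaux $\ell$-adiques entiers sur les corps locaux.
\newblock {\em Bull. Soc. Math. France}, 136:465--503, 2008.

\end{thebibliography}
\end{document}
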